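\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title{\bf\Large Sharp Inequalities between Fractional Perimeters\\
under Nonnegative Ricci Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{13cm}
{\small {\bf Abstract.}\quad
Let $M$ be a complete $n$-manifold with nonnegative Ricci curvature and
asymptotic volume ratio $\theta>0$. For $2\le n\le10$ and $0\le s<t\le1$, we
prove that every set $E\subset M$ of finite positive volume satisfies
$$
\left[\frac{P_s(E)}{\theta P_s(B_1)}\right]^{\frac1{n-s}}
\le\left[\frac{P_t(E)}{\theta P_t(B_1)}\right]^{\frac1{n-t}}.
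$$
Here $P_0$ is the volume, $P_1$ the perimeter, $P_s$ the fractional perimeter,
and $B_1$ the Euclidean unit ball. The constant is sharp on each $M$, and
only balls in $\mathbb R^n$ give equality. This refines Brendle's
isoperimetric inequality into a continuous chain. In these dimensions, it
solves Maz'ya's problem on all such manifolds and, for $M=\mathbb R^n$, proves the
conjecture that balls minimize the ratio of two fractional perimeters. For
$n\ge11$ we obtain an explicit range of orders. The proof rests on an exact
formula which writes the isoperimetric deficits of all fractional orders as
integrals against one nonnegative measure.}
\end{minipage}
\end{center}

\tableofcontents

\section{Introduction}

Among subsets of $\mathbb R^n$ of given volume, balls minimize the perimeter
$P_1$. For $s\in(0,1)$ they also minimize the fractional perimeter
$P_s(E):=\int_E\int_{\mathbb R^n\setminus E}|x-x'|^{-n-s}\,dx'\,dx$ (see
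\cite{fs}). Comparing two such perimeters with each other is harder, since
symmetrization lowers both.

Maz'ya \cite[Problem 1]{m} asked for the best constant in
$P_s\le CP_1^{(n-s)/(n-1)}$. That balls are extremal was proved in the plane
by Lin et al.\ \cite{lyyyz} and by Frank and Ivanisvili \cite{fi}, in
$\mathbb R^3$ by Fan, Li and Zhang \cite{flz}, and in every dimension by Frank
et al.\ \cite{filyyyz} and in a later version of \cite{flz}. A stronger
conjecture says that $[P_s(E)/P_s(B_1)]^{1/(n-s)}$ is nondecreasing in $s$
(see \cite{acmm,fi}). Di Castro et al.\ \cite{dnrv} showed that the ratio of two
fractional perimeters has an optimizer, and compared the two deficits with
an unspecified constant. Alberti et al.\ \cite{acmm} proved the conjecture for
small $C^1$ perturbations of a ball. It is recorded as open in \cite{fi}, even
for $n=2$.

The classical isoperimetric inequality also has a sharp form on manifolds.
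\emph{Throughout, $(M,g)$ is a complete connected Riemannian manifold of
dimension $n\ge2$ such that}
$$
\operatorname{Ric}\ge0\quad\text{and}\quad
\theta:=\lim_{r\to\infty}\frac{|B(o,r)|}{\omega_nr^n}>0,
$$
where $o\in M$ is fixed and $\omega_n$ is the volume of the unit ball
$B_1\subset\mathbb R^n$. Brendle \cite{b} proved that
$P_1(E)\ge n(\theta\omega_n)^{1/n}|E|^{(n-1)/n}$ (see \cite{afm} for $n=3$,
and also \cite{bk}). The solutions of Maz'ya's problem quoted above use convex
hulls or slicing by straight lines, which are not available on $M$.

We treat Maz'ya's problem and the stronger conjecture directly on $M$. Let
$H_\tau$ be the heat kernel of $M$. As in \cite{cfs}, up to normalization,
put for $s\in(0,1)$
$$
P_s(E):=\int_E\int_{M\setminus E}K_s(x,x')\,dx'\,dx,\qquad
K_s(x,x'):=\frac{\pi^{n/2}}{2^s\Gamma(\frac{n+s}2)}
\int_0^\infty H_\tau(x,x')\frac{d\tau}{\tau^{1+s/2}}.
$$
On $\mathbb R^n$ one has $K_s(x,x')=|x-x'|^{-n-s}$. Let $P_0(E):=|E|$ and, for
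$s\in[0,1]$, define the \emph{radius} and the \emph{deficit} of order $s$ by
$$
R_s(E):=\left[\frac{P_s(E)}{\theta P_s(B_1)}\right]^{\frac1{n-s}}
\quad\text{and}\quad
\delta_s(E):=\left[\frac{R_s(E)}{R_0(E)}\right]^{n-s}-1,
$$
where $P_s(B_1)$ is always computed in $\mathbb R^n$. Brendle's inequality
reads $R_0\le R_1$. We call $E$ a \emph{Euclidean ball} if $M$ is isometric to
$\mathbb R^n$ and $E$ is a ball up to a null set.

\begin{theorem}\label{thm:main}
Let $2\le n\le10$ and $0\le s<t\le1$. If $E\subset M$ is measurable,
$0<|E|<\infty$, and $P_t(E)<\infty$, then
\begin{equation}\label{eq:main}
R_s(E)\le R_t(E).
\end{equation}
Equality holds if and only if $E$ is a Euclidean ball. On every $M$, the
supremum of $R_s(E)/R_t(E)$ over all such sets equals $1$.
\end{theorem}

We deduce this from a comparison of deficits which holds in every dimension. Let
$$
A_n:=e\quad\text{if }2\le n\le10,\qquad A_n:=\sqrt{6n}\quad\text{if }n\ge11.
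$$

\begin{theorem}\label{thm:def}
Let $n\ge2$ and $t\in(0,1]$, and let $E\subset M$ be measurable with
$0<|E|<\infty$ and $P_t(E)<\infty$.
\begin{itemize}
\item[\rm(i)] $\delta_t(E)\ge0$, with equality if and only if $E$ is a
Euclidean ball.
\item[\rm(ii)] For any $s\in(0,t)$,
\begin{equation}\label{eq:def}
\frac{A_n^s\,\delta_s(E)}{s(n-s)}\le\frac{A_n^t\,\delta_t(E)}{t(n-t)}.
\end{equation}
\item[\rm(iii)] The conclusions of Theorem \ref{thm:main} hold whenever
$s\in[0,t)$ and $sA_n^{-s}\le tA_n^{-t}$. In particular, they hold whenever
$0\le s<t\le1/\log A_n$.
\end{itemize}
\end{theorem}

\begin{remark}
Let $n\le10$, $0<s<t\le1$, and $q:=\frac{n-s}{n-t}$. Apply \eqref{eq:main} to
the level sets of $u\in C_{\rm c}^\infty(M)$. Minkowski's integral inequality
and the coarea formula then give the Sobolev inequality
$$
\left[\int_M\int_M|u(x)-u(x')|^qK_s(x,x')\,dx\,dx'\right]^{\frac1q}
\le\frac{[2\theta P_s(B_1)]^{1/q}}{\theta P_t(B_1)}\,[u]_t,
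$$
where $[u]_1:=\|\nabla u\|_{L^1(M)}$ and
$[u]_t:=\frac12\iint|u(x)-u(x')|K_t(x,x')\,dx\,dx'$ for $t<1$. Smoothing
characteristic functions shows that the constant is sharp.
\end{remark}

The proof has three steps.

First, we extend $\mathbf 1_E$ to a harmonic function $f$ on
$X:=M\times(0,\infty)$ with the metric $(g+d\rho^2)/\rho^2$. For a Euclidean
ball, $X$ is hyperbolic space and $f=\Phi(Y)$, where $\Phi$ is explicit and $Y$
is the signed distance to a hemisphere. In general we \emph{define}
$Y:=\Phi^{-1}(f)$ and show that $|\nabla Y|\le1$.

Second, we prove that $\delta_s(E)$ is the integral of the defect
$1-|\nabla Y|^2$ against a positive weight (see Proposition \ref{prop:exact}).
The defect does not depend on $s$, and the weight is given by an ordinary
differential equation.

Third, we compare the weights of different orders pointwise (see Theorem
\ref{thm:weight}). This is a problem in one variable.

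Several ingredients have earlier models. The extension is of the type studied
in \cite{cs,st}, with parameter $n/2$ for all $s$. The gradient bound is in the
tradition of Modica \cite{mo} and Kr\"oger \cite{k}; for $M=\mathbb R^n$ it is a
Schwarz lemma for hyperbolic harmonic functions (compare \cite{bu}). In Gaussian
space, deficits were expressed through the defect in the gradient bound of Bakry
and Ledoux \cite{bl} by Eldan \cite{e}; see also \cite{ck}. The passage from
deficits to \eqref{eq:main} by Bernoulli's inequality is that of
\cite{filyyyz}.

Section \ref{sec:defect} contains the first two steps. In Section
\ref{sec:weight} we state the comparison of weights, deduce Theorems
\ref{thm:main} and \ref{thm:def} from it, and then prove it.

We do not settle the conjecture for all pairs of orders when $n\ge11$. The
dimension is restricted at one point only: we need the constant $\Lambda$ in
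\eqref{eq:Lambda} to be at most $1/s$, and our bound for it grows like
$\frac12\log n$.

We write $d$ for the distance on $M$ and $\psi:=\Gamma'/\Gamma$. The notation
$a\lesssim b$ means $a\le Cb$, and $a\sim b$ means $a\lesssim b\lesssim a$; the
constant may depend on $M$, $E$, and the order. For $s\in(0,1)$ we abbreviate
$$
p:=n-s,\qquad \nu:=n-2s,\qquad k:=p(1-s),\qquad \beta:=\frac{n+s}2-1.
$$
All four numbers are positive, and $p>1$. For $y\in\mathbb R$ we write
$$
c:=\cosh y,\qquad T:=\tanh y,\qquad z:=c^{-2}=1-T^2.
$$

\section{From Fractional Perimeter to the Gradient Defect}\label{sec:defect}

In Subsection \ref{sec:ext} we construct $Y$ and bound its gradient. In
Subsection \ref{sec:exact} we prove the exact formula for the deficit.

\subsection{The Hyperbolic Extension}\label{sec:ext}

By the Bishop--Gromov theorem, $r^{-n}|B(x,r)|$ is nonincreasing and lies
between $\theta\omega_n$ and $\omega_n$. We use three known facts about the
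heat kernel: see \cite{ly} for (i), \cite{li} for (ii), and \cite{bl,dm} for
(iii).

\begin{lemma}\label{lem:heat}
\begin{itemize}
\item[\rm(i)] $\int_MH_\tau(x,x')\,dx'=1$ and, with $d=d(x,x')$,
$$\tau^{-n/2}e^{-d^2/(3\tau)}\lesssim H_\tau(x,x')\lesssim
\tau^{-n/2}e^{-d^2/(5\tau)}.$$
\item[\rm(ii)] For fixed $x'\in M$ and $L>0$,
$\theta(4\pi\tau)^{n/2}e^{d(x,x')^2/(4\tau)}H_\tau(x,x')\to1$ as
$\tau\to\infty$, uniformly for $d(x,x')\le L\sqrt\tau$.
\item[\rm(iii)] If $E$ has finite volume and perimeter, then
$\int_{M\setminus E}e^{\tau\Delta_M}\mathbf 1_E\le\sqrt{\tau/\pi}\,P_1(E)$.
\end{itemize}
\end{lemma}

By (i), $K_s\sim d^{-n-s}$. The two sides of (iii) are asymptotically equal
as $\tau\to0^+$ for $B_1\subset\mathbb R^n$, and the left side is always at most
$|E|$. Integrating against $\tau^{-1-t/2}$, we see that a set of finite
positive volume and finite perimeter has $P_t(E)<\infty$ for all $t\in(0,1)$, and
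\begin{equation}\label{eq:limsup}
\limsup_{t\to1^-}\delta_t(E)\le\delta_1(E).
\end{equation}

Let $X:=M\times(0,\infty)$, $\bar g:=(g+d\rho^2)/\rho^2$, and $\xi:=\log\rho$.
Then $\bar g=d\xi^2+e^{-2\xi}g$ is complete, and
$$
\operatorname{Ric}_X=\operatorname{Ric}_M-n\bar g\ge-n\bar g,\qquad
\Delta_X=\rho^2\Delta_M+\partial_\xi^2-n\partial_\xi,\qquad
d\mu=\rho^{-n}\,dx\,d\xi,
$$
where $\mu$ is the volume measure of $X$. From now on $\nabla$ refers to
$\bar g$. For $0<|E|<\infty$, define
$$
f(x,\rho):=\int_E\Pi_\rho(x,x')\,dx',\qquad
\Pi_\rho:=\frac1{\Gamma(n/2)}\int_0^\infty
\left(\frac{\rho^2}{4\tau}\right)^{n/2}e^{-\rho^2/(4\tau)}H_\tau\,\frac{d\tau}\tau.
$$
An integration by parts in $\tau$ gives $\Delta_Xf=0$. Also $0<f<1$ and
$f(\cdot,\rho)\to\mathbf 1_E$ in $L^2(M)$ as $\rho\to0^+$. By Lemma
\ref{lem:heat}(i),
\begin{equation}\label{eq:poisson}
\Pi_\rho(x,x')\lesssim\left[\frac{\rho}{\rho^2+d(x,x')^2}\right]^n.
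\end{equation}
Let
$$
J:=\int_{\mathbb R}\cosh^{-n}v\,dv,\qquad
\Phi(y):=\frac1J\int_{-\infty}^y\cosh^{-n}v\,dv,\qquad Y:=\Phi^{-1}(f).
$$
Then $\min\{f,1-f\}\sim\Phi'(Y)\sim e^{-n|Y|}$, and the equation for $f$ becomes
\begin{equation}\label{eq:Y}
\Delta_XY=n\tanh Y\,|\nabla Y|^2.
\end{equation}

\begin{proposition}\label{prop:grad}
Let $0<|E|<\infty$. Then $|\nabla Y|\le1$ on $X$. Moreover,
$|\nabla Y|\equiv1$ if and only if $E$ is a Euclidean ball.
\end{proposition}

\begin{proof}
Let $Q:=|\nabla Y|^2$. On a complete manifold with Ricci curvature bounded
below, the logarithm of a positive harmonic function has bounded gradient
\cite{y}. Applying this to $f$ and $1-f$ shows that $Q$ is bounded.

Where $Q>0$, the second derivative of $Y$ in the direction
$\nabla Y/|\nabla Y|$ is $Y_{11}=\langle\nabla Y,\nabla Q\rangle/(2Q)$. The
Cauchy--Schwarz inequality in the other $n$ directions and \eqref{eq:Y} give
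\begin{equation}\label{eq:CS}
|\nabla^2Y|^2\ge\frac{(\Delta_XY-Y_{11})^2}{n}
\ge n\tanh^2Y\,Q^2-\tanh Y\,\langle\nabla Y,\nabla Q\rangle.
\end{equation}
Also $\langle\nabla Y,\nabla\Delta_XY\rangle
=n(1-\tanh^2Y)Q^2+n\tanh Y\,\langle\nabla Y,\nabla Q\rangle$. Hence Bochner's
formula yields
$$
\tfrac12\Delta_XQ\ge nQ(Q-1)+(n-1)\tanh Y\,\langle\nabla Y,\nabla Q\rangle.
$$
By the Omori--Yau principle \cite{y}, there is a sequence of points along which
$Q\to\sup Q$, $|\nabla Q|\to0$, and $\limsup\Delta_XQ\le0$. Thus $\sup Q\le1$.

Suppose that $Q\equiv1$. Then equality holds in \eqref{eq:CS}, so
$\nabla^2Y=\tanh Y\,(\bar g-dY\otimes dY)$. Therefore $u:=\sinh Y$ satisfies
$\nabla^2u=u\bar g$. If $\nabla_0^2$ is the Hessian of the product metric
$g_0:=g+d\rho^2$, then
$$\rho\nabla^2u=\nabla_0^2(\rho u)-(\partial_\rho u)g_0.$$
So $\nabla_0^2(\rho u)=-\kappa g_0$ for some function $\kappa$. The mixed
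derivatives vanish, whence $\rho u=a(x)+b(\rho)$, and
$\kappa=-b''(\rho)=-\Delta_Ma(x)/n$ is constant. By \eqref{eq:poisson},
$e^Y\lesssim1/\rho$ for large $\rho$. Thus $-\rho u\gtrsim\rho^2$ for large
$\rho$, and $\kappa>0$.

A complete manifold carrying a function with Hessian $-\kappa g$, where
$\kappa$ is a nonzero constant, is isometric to $\mathbb R^n$ \cite{t}. Then
$a(x)=a(x_0)-\kappa|x-x_0|^2/2$ for some $x_0$. Each $f(\cdot,\rho)$ is
therefore radially decreasing about $x_0$, and letting $\rho\to0^+$ shows that
$E$ is a ball.

Conversely, let $E=B_1\subset\mathbb R^n$, and let $Y_0$ be the signed
hyperbolic distance to the unit hemisphere, positive inside. Then
$|\nabla Y_0|=1$ and $\Delta_XY_0=n\tanh Y_0$. So $\Phi(Y_0)$ is a bounded harmonic
function with boundary values $\mathbf 1_{B_1}$ off the unit sphere. It equals
the Poisson integral $f$, that is, $Y=Y_0$. Other balls are obtained by
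translation and dilation.
\end{proof}

The volume of $E$ can be read off from the behaviour of $Y$ at infinity.

\begin{lemma}\label{lem:far}
Let $E$ be bounded with $|E|>0$, and let $R:=R_0(E)$. For any $L>0$,
\begin{equation}\label{eq:far}
e^{Y(x,\rho)}=[1+o(1)]\frac{R\rho}{\rho^2+d(x,o)^2}\quad\text{as }\rho\to\infty,
\end{equation}
uniformly for $d(x,o)\le L\rho$. Consequently,
\begin{equation}\label{eq:height}
\log\frac\rho R\le-Y\le|Y|\quad\text{on }X.
\end{equation}
\end{lemma}

\begin{proof}
Substitute $\tau=\rho^2v$ in the definition of $\Pi_\rho$. Lemma
\ref{lem:heat}(i), (ii) and dominated convergence in $(v,x')$ give
$$
f(x,\rho)=[1+o(1)]\frac{|E|\,\Gamma(n)}{\theta\pi^{n/2}\Gamma(n/2)}
\left[\frac\rho{\rho^2+d(x,o)^2}\right]^n
$$
with the stated uniformity. On the other hand,
$\Phi(y)=[1+o(1)]2^ne^{ny}/(nJ)$ as $y\to-\infty$. Since
$J=\sqrt\pi\,\Gamma(\frac n2)/\Gamma(\frac{n+1}2)$, the duplication formula gives
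$2^n/(nJ)=\omega_n\Gamma(n)/[\pi^{n/2}\Gamma(n/2)]$. As $|E|=\theta\omega_nR^n$,
this proves \eqref{eq:far}.

By Proposition \ref{prop:grad}, $|\partial_\xi Y|\le1$. So, for fixed $x$, the
function $Y+\xi$ is nondecreasing in $\xi$. Its limit is $\log R$ by
\eqref{eq:far}, which proves \eqref{eq:height}.
\end{proof}

\subsection{An Exact Formula for the Deficit}\label{sec:exact}

The following observation will be used three times.

\begin{lemma}\label{lem:bump}
Let $F$ be a $C^1$ function on an open interval which tends to $0$ at both ends.
Suppose that, on each component of $\{F>0\}$, the derivative $F'$ is the
product of a positive function and a nondecreasing function. Then $F\le0$.
\end{lemma}

\begin{proof}
The function $F$ tends to $0$ at both ends of such a component. Hence $F'$ is
positive at one of its points and negative at a later one, contrary to the
assumption.
\end{proof}

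We next construct the profile from which the weight is built.

\begin{lemma}\label{lem:profile}
For $s\in(0,1)$ there is a smooth even function $W=W_s$ on $\mathbb R$ such that
\begin{equation}\label{eq:W}
W''-\nu TW'=z(kW-z^\beta),
\end{equation}
$W$ is nonincreasing on $[0,\infty)$, $W(\infty)>0$, and $|W'|\lesssim z$. The
map $s\mapsto W_s$ is $C^1$ with values in $C_b^1(\mathbb R)$. The
function $\varphi_s:=c^{-p}W_s$ satisfies
\begin{equation}\label{eq:phi}
\varphi_s''+nT\varphi_s'+s(n-s)\varphi_s=-c^{-2n}.
\end{equation}
\end{lemma}

\begin{proof}
For $y\ge0$ let
$$
\mathcal V\phi(y):=\int_y^\infty\left[\int_y^v
\left(\frac{\cosh w}{\cosh v}\right)^\nu dw\right]\phi(v)\,dv .
$$
Then $(\mathcal V\phi)'=-c^\nu\int_y^\infty\phi(v)\cosh^{-\nu}v\,dv$ and
$(\mathcal V\phi)''-\nu T(\mathcal V\phi)'=\phi$. Since
$e^{w-v}\le\cosh w/\cosh v\le2e^{w-v}$ for $0\le w\le v$, the kernel of
$\mathcal V$ and its $s$-derivatives are bounded, locally uniformly in $s$. The
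function $z$ decays exponentially. Hence the Volterra equations
$$
W^{(1)}=1+\mathcal V(kzW^{(1)})\quad\text{and}\quad
W^{(2)}=\mathcal V(z^{\beta+1})+\mathcal V(kzW^{(2)})
$$
are solved by their Neumann series in $C_b^1[0,\infty)$, and the solutions are
$C^1$ in $s$. Both are positive, and their derivatives are negative and $O(z)$. Put
$$
W:=\frac{(W^{(2)})'(0)}{(W^{(1)})'(0)}\,W^{(1)}-W^{(2)}.
$$
Then $W$ solves \eqref{eq:W}, $W'(0)=0$, and $W(\infty)>0$. Its even extension
solves \eqref{eq:W} on $\mathbb R$.

The function $F:=c^{-\nu}W'$ vanishes at $0$ and at $\infty$, and
$F'=c^{-\nu}z(kW-z^\beta)$. The last factor increases wherever $W'>0$. So
$W'\le0$ on $(0,\infty)$ by Lemma \ref{lem:bump}. Finally, substituting
$\varphi_s=c^{-p}W$ turns the left side of \eqref{eq:phi} into
$c^{-p}(W''-\nu TW'-kzW)=-c^{-2n}$.
\end{proof}

Define the positive even \emph{weight}
\begin{equation}\label{eq:m}
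m_s(y):=\frac{\Gamma(n-s)}{2\pi^{n/2}\Gamma(\frac n2+1-s)}\,
\frac{\varphi_s(y)}{2^{n-s}W_s(\infty)}.
\end{equation}

\begin{proposition}\label{prop:exact}
Let $s\in(0,1)$, let $E\subset M$ be a nonempty bounded open set with smooth
boundary, and let $R:=R_0(E)$. Then
\begin{equation}\label{eq:exact}
\frac{\delta_s(E)}{s(n-s)}=\frac1\theta\int_X\left(\frac\rho R\right)^{n-s}
m_s(Y)\left(1-|\nabla Y|^2\right)d\mu .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:Y} and \eqref{eq:phi},
\begin{equation}\label{eq:pointwise}
(\Delta_X+sp)\varphi_s(Y)=sp\,\varphi_s(Y)(1-|\nabla Y|^2)-J^2|\nabla f|^2 .
\end{equation}
Let $Z(\xi):=\rho^{-s}\int_M\varphi_s(Y(x,\rho))\,dx$. Lemma \ref{lem:profile} and
Proposition \ref{prop:grad} give
$$
|\nabla f|^2+|\nabla\varphi_s(Y)|\lesssim\varphi_s(Y)\sim\min\{f,1-f\}^{p/n}.
$$
By \eqref{eq:poisson}, these functions are $O([1+d(x,o)]^{-2p})$, locally
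uniformly in $\rho$. They are integrable over $M$ because $2p>n$. In particular
$|Z'|\lesssim Z$. We integrate \eqref{eq:pointwise} over $M$ against cutoff
functions whose gradients tend to zero uniformly. The term with $\Delta_M$
disappears in the limit, and we get
\begin{equation}\label{eq:Z}
Z''-\nu Z'=\rho^{-s}\int_M
\left[sp\,\varphi_s(Y)(1-|\nabla Y|^2)-J^2|\nabla f|^2\right]dx .
\end{equation}
This holds in distributions, and then classically, since the right side is
continuous.

We next find the limits of $Z$. By \eqref{eq:poisson},
$\min\{f,1-f\}\lesssim\min\{1,\rho/d(x,\partial E)\}^n$ everywhere, and
$f\lesssim\rho^nd(x,o)^{-2n}$ outside a fixed ball. Since $\partial E$ is smooth
and $p>1$, it follows that $Z\lesssim\rho^{1-s}$ for $\rho\le1$. So $Z$ and $Z'$
tend to $0$ as $\xi\to-\infty$.

For $\rho\ge1$ we have $\varphi_s(Y)\lesssim[\rho/(\rho^2+d(x,o)^2)]^p$. The
region $d(x,o)>L\rho$ therefore contributes $O(L^{-\nu})$ to $Z$. On its
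complement we use \eqref{eq:far}, the limit $e^{-py}\varphi_s(y)\to2^pW_s(\infty)$
as $y\to-\infty$, and the definition of $\theta$. This gives
\begin{equation}\label{eq:Zinf}
\nu Z(\infty)=\nu\,2^pW_s(\infty)R^p\,\theta\int_{\mathbb R^n}\frac{dv}{(1+|v|^2)^p}
=\theta R^pb_s,
\end{equation}
where $b_s:=2^{p+1}\pi^{n/2}W_s(\infty)\Gamma(\frac n2+1-s)/\Gamma(n-s)$. Note that
$m_s=\varphi_s/b_s$.

The energy term is a multiple of $P_s(E)$. Indeed,
$f(\cdot,\rho)=\phi(\rho\sqrt{-\Delta_M})\mathbf 1_E$ with
$\phi(r):=\Gamma(n/2)^{-1}\int_0^\infty v^{n/2-1}e^{-v-r^2/(4v)}\,dv$. By the
spectral theorem,
$$
J^2\int_X\rho^p|\nabla f|^2\,d\mu
=J^2\int_0^\infty r^{1-s}(\phi^2+\phi'^2)\,dr\;
\|(-\Delta_M)^{s/4}\mathbf 1_E\|_{L^2(M)}^2=C_{n,s}P_s(E).
$$
In the last step we used $\int_{M\setminus E}e^{\tau\Delta_M}\mathbf 1_E
=\langle\mathbf 1_E,(1-e^{\tau\Delta_M})\mathbf 1_E\rangle$. The constant
$C_{n,s}\in(0,\infty)$ depends only on $n$ and $s$.

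Since $Z$ has a finite limit, $Z'(\xi_j)\to0$ for some $\xi_j\to\infty$.
Integrating \eqref{eq:Z} over $(-j,\xi_j)$ and using monotone convergence, we obtain
$$
C_{n,s}P_s(E)=\theta R^pb_s+sp\int_X\rho^p\varphi_s(Y)(1-|\nabla Y|^2)\,d\mu .
$$
For $B_1\subset\mathbb R^n$ the integral vanishes by Proposition
\ref{prop:grad}, so $C_{n,s}P_s(B_1)=b_s$. Dividing by $\theta R^pb_s$ gives
\eqref{eq:exact}.
\end{proof}

General sets are reached by the usual approximation.

\begin{lemma}\label{lem:approx}
Let $t\in(0,1)$, $0<|E|<\infty$, and $P_t(E)<\infty$. Then there are bounded open
sets $E_j$ with smooth boundary such that $|E_j\triangle E|\to0$ and
$P_t(E_j)\to P_t(E)$.
\end{lemma}

\begin{proof}
Let $\eta_L:=\min\{1,(2-d(\cdot,o)/L)_+\}$. Since $K_t\sim d^{-n-t}$,
$$
[(1-\eta_L)\mathbf 1_E]_t\le\iint[1-\eta_L(x)]\,
|\mathbf 1_E(x)-\mathbf 1_E(x')|K_t\,dx\,dx'+CL^{-t}|E|\to0
$$
as $L\to\infty$. In relatively compact charts, $K_t$ is comparable to the
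Euclidean kernel. A finite partition of unity and mollification therefore give
$u_j\in C_{\rm c}^\infty(M)$ with
$\varepsilon_j^2:=\|u_j-\mathbf 1_E\|_{L^1}\to0$ and $[u_j]_t\to P_t(E)$. As
$\int_0^1P_t(\{u_j>a\})\,da\le[u_j]_t$, Sard's theorem provides a regular value
$a_j\in(\varepsilon_j,1-\varepsilon_j)$ for which $E_j:=\{u_j>a_j\}$ satisfies
$P_t(E_j)\le[u_j]_t/(1-2\varepsilon_j)$. Moreover,
$|E_j\triangle E|\le\varepsilon_j$, and Fatou's lemma gives
$P_t(E)\le\liminf P_t(E_j)$.
\end{proof}

\section{The Monotonicity of the Weights}\label{sec:weight}

By \eqref{eq:height}, the weight in \eqref{eq:exact} is only evaluated where
$\rho/R\le e^{|Y|}$. In that region we have the following comparison.

\begin{theorem}\label{thm:weight}
Let $y\in\mathbb R$ and $0<r\le e^{|y|}$. Then $s\mapsto A_n^s\,r^{n-s}m_s(y)$ is
nondecreasing on $(0,1)$.
\end{theorem}

We first deduce the results of the introduction from it.

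\begin{proof}[Proof of Theorem \ref{thm:def}]
Let $t<1$, and take $E_j$ from Lemma \ref{lem:approx}. By \eqref{eq:poisson}, the
extensions of $\mathbf 1_{E_j}$ converge to $f$ locally uniformly. They are
harmonic, so their gradients converge as well. Proposition \ref{prop:exact} and
Fatou's lemma give
$$
\frac{\delta_t(E)}{t(n-t)}\ge\frac1\theta\int_X\left[\frac\rho{R_0(E)}\right]^{n-t}
m_t(Y)(1-|\nabla Y|^2)\,d\mu .
$$
With Proposition \ref{prop:grad}, this proves (i); that Euclidean balls have
zero deficit is clear by scaling. By Proposition \ref{prop:exact},
\eqref{eq:height}, and Theorem \ref{thm:weight}, each $E_j$ satisfies
\eqref{eq:def}. Since $P_s(E)\le\liminf P_s(E_j)$, so does $E$.

For $t=1$, both \eqref{eq:def} and $\delta_1(E)\ge0$ follow from the case $t<1$
and \eqref{eq:limsup}. If $\delta_1(E)=0$, then $\delta_{1/2}(E)=0$ by
\eqref{eq:def}, so $E$ is a Euclidean ball. This proves (i) and (ii).

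Under the assumption of (iii), let $q:=\frac{n-s}{n-t}>1$. Then
$\delta_s(E)\le q\delta_t(E)$, by (ii) if $s>0$ and by (i) if $s=0$. Hence
$$
1+\delta_s(E)\le1+q\delta_t(E)\le[1+\delta_t(E)]^q,
$$
which is \eqref{eq:main}. The last inequality is strict unless $\delta_t(E)=0$,
so the equality case follows from (i).

Finally, the Bishop--Gromov theorem gives $P_1(B(o,r))\le n|B(o,r)|/r$ for almost
every $r$. For such $r$ we have $1+\delta_1(B(o,r))\le R_0(B(o,r))/r$, which
tends to $1$ as $r\to\infty$. By (i) and (ii), the deficits of these balls of
every order tend to $0$. Thus $R_s/R_t\to1$ along them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Here $A_n=e$, and $se^{-s}$ increases on $[0,1]$. So Theorem \ref{thm:def}(iii)
applies to all pairs $s<t$.
\end{proof}

It remains to prove Theorem \ref{thm:weight}. In Subsection \ref{sec:comp} we bound
$\partial_y\partial_s\log\varphi_s$ by a polynomial in $\tanh y$. In Subsection
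\ref{sec:proof} we integrate this bound.

\subsection{A Derivative Comparison for the Profiles}\label{sec:comp}

Fix $s\in(0,1)$ and an integer $N\ge(n+1)/2$, so that $N\ge2$ and $N>\beta+1$. Put
$$
h:=\partial_s\log\varphi_s=\log c+\partial_s\log W_s,
$$
and
$$
a_j(\nu):=\prod_{i=1}^j\left(1-\frac1{\nu+2i}\right),\qquad
G(y):=T\sum_{j=0}^{N-1}a_j(\nu)z^j,
$$
where $a_0:=1$.

\begin{proposition}\label{prop:comp}
For any $y\ge0$, $h'(y)\le G(y)$.
\end{proposition}

We need one more property of $W$. Regard $W$ as a function of $z\in(0,1]$ and let
$U:=dW/dz$. Then $W'=-2zTU$, and $U$ is nonnegative and bounded by Lemma
\ref{lem:profile}. Since $W$ is smooth and even in $y$, $U$ is smooth up to $z=1$.

\begin{lemma}\label{lem:V}
The function $V:=z^{1-N}U$ is nonincreasing in $z$, and hence nondecreasing in
$y\ge0$.
\end{lemma}

\begin{proof}
In the variable $z$, equation \eqref{eq:W} reads
\begin{equation}\label{eq:Wz}
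4z(1-z)U_z+[(2\nu+4)(1-z)-2z]U-kW=-z^\beta .
\end{equation}
Differentiate this and substitute $U=z^{N-1}V$. The result is
$$
4z(1-z)V_{zz}+[(2\nu+8N)(1-z)-6z]V_z
=\left(C_1-C_2\frac{1-z}z\right)V-\beta z^{\beta-N},
$$
where $C_1:=2\nu+k+6N$ and $C_2:=(N-1)(4N+2\nu)>0$. Let
$\varpi:=z^{\nu/2+2N}(1-z)^{3/2}$ and $F:=\varpi V_z$. By \eqref{eq:Wz},
$U_z=O(1/z)$ as $z\to0^+$, so $V_z=O(z^{-N})$. Hence $F$ tends to $0$ at both ends
of $(0,1)$. On a component of $\{F>0\}$, the function $V$ is increasing and
positive, and
$$
F_z=\frac{\varpi V}{4z(1-z)}\left(C_1-C_2\frac{1-z}z-\frac{\beta z^{\beta-N}}V\right).
$$
The last factor is increasing there, since $0<\beta<N$. Lemma \ref{lem:bump}
gives $F\le0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:comp}]
Differentiate \eqref{eq:phi} in $s$, write $\partial_s\varphi_s=h\varphi_s$, and
note that $\partial_s[s(n-s)]=\nu$. With $\sigma:=c^n\varphi_s^2=c^{-\nu}W^2$, this
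gives
\begin{equation}\label{eq:h}
\frac{(\sigma h')'}\sigma=\frac{z^{\beta+1}}{W}h-\nu .
\end{equation}
By Lemma \ref{lem:profile}, $h$ is even, $h'$ is bounded, and $h\to\infty$ as
$|y|\to\infty$. At a minimum point of $h$ the left side of \eqref{eq:h} is
nonnegative. Therefore $h>0$ on $\mathbb R$.

Next, $(Tz^j)'-\nu T^2z^j=(\nu+2j+1)z^{j+1}-(\nu+2j)z^j$ and
$(\nu+2j+2)a_{j+1}=(\nu+2j+1)a_j$. So the sum telescopes:
\begin{equation}\label{eq:G}
G'-\nu TG=\gamma z^N-\nu,\qquad
\gamma:=\nu\prod_{i=0}^{N-1}\frac{\nu+2i+1}{\nu+2i}>\nu .
\end{equation}
Since $a_j$ decreases in $j$, the nonnegative function
\begin{equation}\label{eq:TG}
TG=1-\sum_{j=1}^{N-1}(a_{j-1}-a_j)z^j-a_{N-1}z^N
\end{equation}
is nondecreasing in $y\ge0$.

Let $F:=\sigma(h'-G)$, which vanishes at $0$ and at $\infty$. From \eqref{eq:h},
\eqref{eq:G}, $\sigma'/\sigma=-\nu T+2W'/W$, and $W'=-2z^NTV$, we obtain
$$
F'=\frac{\sigma z^N}{W}\left[h\,z^{\beta+1-N}-\gamma W+4V\cdot TG\right].
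$$
On a component of $\{F>0\}$ in $(0,\infty)$ we have $h'>G\ge0$. As $h>0$ and
$\beta+1<N$, the first term in the bracket is nondecreasing there. The second is
nondecreasing by Lemma \ref{lem:profile}, and the third by Lemma \ref{lem:V} and
\eqref{eq:TG}. Lemma \ref{lem:bump} now gives $F\le0$.
\end{proof}

\subsection{Proof of the Monotonicity of the Weights}\label{sec:proof}

Integrating term by term, we have, for $y\ge0$,
\begin{equation}\label{eq:S}
S_{\nu,N}(y):=\int_y^\infty[G(v)-1]\,dv
=\sum_{j=1}^{N-1}\frac{a_j(\nu)}{2j}z^j+\log\frac{1+T}2 .
\end{equation}
All dimensions up to ten are covered by one numerical bound.

\begin{lemma}\label{lem:num}
For any $y\ge0$, $S_{8,6}(y)<0.362$.
\end{lemma}

\begin{proof}
Let $\nu=8$ and $N=6$. By \eqref{eq:G},
$$
[c^{-8}(G-1)]'=c^{-8}(1-T)\left[\gamma(1+T)^6(1-T)^5-8\right].
$$
Here $\gamma>8$, and $(1+T)^6(1-T)^5$ is log-concave in $T$, equals $1$ at $T=0$,
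and vanishes at $T=1$. So $c^{-8}(G-1)$ first increases from $-1$ and then
decreases to $0$. Hence $G-1$ changes sign exactly once, from negative to positive, and
$S_{8,6}$ is largest at that point. Let $T_0$ be the value of $T$ there.

The coefficients $a_1,\ldots,a_5$ are
$\frac9{10},\frac{33}{40},\frac{429}{560},\frac{1287}{1792},\frac{2431}{3584}$.
At $T=0.23$ we have $z=0.9471$, and the numbers $a_jz^j$, $1\le j\le5$, are less than
\begin{equation}\label{eq:numbers}
0.8524,\quad0.7401,\quad0.6509,\quad0.5779,\quad0.5169,
\end{equation}
respectively. So $G<0.23\cdot4.3382<1$ there. At $T=0.235$ we have $z>0.94$, and the
same numbers exceed $0.846$, $0.728$, $0.636$, $0.560$, $0.497$. So
$G>0.235\cdot4.267>1$ there. Thus $0.23<T_0<0.235$, and \eqref{eq:S} and
\eqref{eq:numbers} give
$$
\max S_{8,6}<0.8437+\log0.6175<0.8437-0.4820<0.362. \qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weight}]
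Since $m_s$ is even, we may assume that $y\ge0$. As $v\to\infty$,
$h(v)-v\to\partial_s\log[2^{n-s}W_s(\infty)]$. Hence Proposition \ref{prop:comp} gives
$$
\partial_s\log\frac{\varphi_s(y)}{2^{n-s}W_s(\infty)}
=y-\int_y^\infty[h'(v)-1]\,dv\ge y-S_{\nu,N}(y).
$$
By \eqref{eq:m} and $\log r\le y$, it follows that
\begin{equation}\label{eq:Lambda}
-\partial_s\log[r^{n-s}m_s(y)]\le\Lambda:=
\psi(n-s)-\psi\left(\frac n2+1-s\right)+\sup_{v\ge0}S_{\nu,N}(v).
\end{equation}
We must show that $\Lambda\le\log A_n$ for a suitable $N$.

Let $D_n(s):=\psi(n-s)-\psi(\frac n2+1-s)$. By the duplication formula and the
concavity of $\psi$,
$$
D_n(s)=\log2-\frac12\left[\psi\left(\frac n2+1-s\right)-\psi\left(\frac{n-s}2\right)\right]
-\frac12\left[\psi\left(\frac n2+1-s\right)-\psi\left(\frac{n+1-s}2\right)\right]
$$
is less than $\log2$ and is increasing in $n$.

If $n\ge11$, take $N:=\lfloor n/2\rfloor+1$. By \eqref{eq:S},
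$$
\Lambda\le\log2+\frac12\sum_{j=1}^{\lfloor n/2\rfloor}\frac1j
\le\frac12\log(2en)<\log A_n .
$$

If $n\le10$, take $N:=6$. The functions $a_j$ are increasing, and
$a_j'(\nu)\le j/100$ for $\nu\ge8$. Since $\nu\le8+2(1-s)$, \eqref{eq:S} and Lemma
\ref{lem:num} give
$$
S_{\nu,6}\le S_{8,6}+\frac{1-s}{20}<0.362+\frac{1-s}{20}.
$$
Moreover,
$$
D_n(s)\le D_{10}(s)=\sum_{i=5}^8\frac1{i+1-s}
\le\sum_{i=5}^8\left[\frac1i-\frac{1-s}{i(i+1)}\right]
=\frac{533}{840}-\frac{4(1-s)}{45}.
$$
Adding the two bounds, we get $\Lambda<0.362+0.635<1=\log A_n$.
\end{proof}

\end{document}
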